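\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\KK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\mathbf n}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}
\title[Realization of Limit Laminations]{Realization of Limit Laminations of Embedded Minimal Disks}
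\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the structure theory of Colding--Minicozzi and Meeks. In any Riemannian three-manifold, every minimal lamination is locally the set of limit leaves of a sequence of embedded minimal disks. The curvature can be made to blow up exactly where a prescribed orthogonal $C^{1,1}$ curve meets the lamination. The construction is global along the leaves and shows that every strictly stable minimal disk or annulus occurs as a leaf. For surfaces that are only locally disks, it allows leaves of any genus and any finite number of singular curves.
\end{abstract}
\maketitle

\section{Introduction}
Consider minimal surfaces $\Sigma_n$, properly embedded in open sets $\Omega_n$ that increase to a Riemannian three-manifold $\Omega$. Along a subsequence, their curvatures blow up on a closed set $K$ and are locally bounded elsewhere, and the surfaces converge in $\Omega\setminus K$ to a minimal lamination $\LL$. In the terminology of Bernstein and Tinaglia \cite{BT}, $(\Omega,K,\LL,\{\Sigma_n\})$ is a \emph{minimal surface sequence}, and it is a \emph{minimal disk sequence} when the $\Sigma_n$ are disks. The papers \cite{BT,HW2,W} all start from the following problem.
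\begin{quote}
Determine the pairs $(K,\LL)$ that are limits of embedded minimal disks.
\end{quote}

Several necessary conditions are known. Colding and Minicozzi \cite{CM} proved that $K$ lies locally in a Lipschitz curve, and that through each point of $K$ there is a leaf whose closure is smooth there. When $\LL$ extends across $K$ to a foliation, Meeks \cite{M1,M2} proved that $K$ is locally a $C^{1,1}$ curve orthogonal to the leaves. In general, White \cite{W} showed that $K$ lies locally in an orthogonal $C^1$ curve. Limit leaves are stable, by \cite{MPR}. Finally, Bernstein and Tinaglia \cite{BT} proved that all leaves are disks or annuli when $\Omega$ is the interior of a compact oriented mean-convex manifold without closed minimal surfaces.

The known examples are far more special than these conditions. Following \cite{CMex,D,Kh}, Hoffman and White \cite{HW1} and Kleene \cite{K1} realized every closed subset of a line in $\R^3$ as a singular set, with horizontal disks as the limit leaves. Meeks and Weber \cite{MW} realized $C^{1,1}$ curves, with the normal planes as leaves. Hoffman and White \cite{HW2} later obtained certain rotationally invariant leaves, among them area-minimizing catenoids, in rotationally invariant metrics. These constructions depend on the Weierstrass representation or on symmetry, and in the Euclidean ones every leaf through a singular point is flat. This leaves open a basic point.
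\begin{quote}
Do the limit leaves of a minimal disk sequence satisfy any local condition, other than that they form a minimal lamination?
\end{quote}

We show that they do not, whatever the ambient metric.

\begin{thm}\label{LocalThm}
Let $\MM$ be a minimal lamination of a Riemannian three-manifold and let $p\in\MM$. Let $c$ be an embedded $C^{1,1}$ curve through $p$ that is orthogonal to each leaf it meets. Then $p$ has arbitrarily small neighborhoods $\Omega$ carrying a minimal disk sequence $(\Omega,K,\LL,\{\Sigma_n\})$ such that
\begin{enumerate}
\item $K=c\cap\MM\cap\Omega$;
\item the union of the limit leaves of $\LL$ is $(\MM\cap\Omega)\setminus K$;
\item each component of $\Omega\setminus\MM$ contains exactly one further leaf of $\LL$, which is a disk.
\end{enumerate}
\end{thm}

Such a curve $c$ always exists: the unit normal of $\MM$ is locally Lipschitz \cite{So}, and one may integrate any Lipschitz extension of it. For foliations, Theorem \ref{LocalThm} and the theorem of Meeks together solve the local problem completely.

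\begin{cor}\label{IffCor}
Let $\mathcal F$ be a minimal foliation and let $K$ be a closed set containing a point $p$. The pair $(K,\mathcal F\setminus K)$ is, near $p$, the limit of a minimal disk sequence if and only if $K$ agrees near $p$ with the orthogonal trajectory of $\mathcal F$ through $p$.
\end{cor}

The leaves need not be small. The next result shows that the two topological types allowed by \cite{BT} occur with essentially arbitrary geometry.

\begin{thm}\label{LeafThm}
Let $L$ be a compact, embedded, two-sided, strictly stable minimal disk or annulus in a Riemannian three-manifold. Let $K$ consist of any one interior point of $L$ if $L$ is a disk, and let $K=\emptyset$ if $L$ is an annulus. Then the interior $L^\circ$ has a neighborhood $\Omega$ carrying a minimal disk sequence whose singular set is $K$ and whose only limit leaf is $L^\circ\setminus K$.
\end{thm}

Both theorems follow from Theorem \ref{StackThm}. There the leaves may have any compact topological type with nonempty boundary, and there may be any finite number of singular curves, each of either handedness. No balancing condition is needed, in contrast with the complete surfaces with several helicoidal axes built in $\R^3$ by Traizet and Weber \cite{TW}.

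The proof perturbs a surface that winds through a family of leaves with a small, slowly varying pitch $\eps$. Perturbations of helicoids in $\R^3$ were used earlier by Breiner and Kleene \cite{BK} and by Kleene \cite{K2}. There are two main difficulties. The first is to invert the linearized operator uniformly in the number of turns. We impose no boundary condition, and combine an explicit inverse near the axes with a Runge-type argument, in the manner of Lax \cite{La} and Malgrange \cite{Ma}, away from them. The second is that our bound for the correction, $\eps^{1/2}$, is much larger than the distance between sheets. Embeddedness comes instead from an approximate screw symmetry, which forces adjacent sheets to be corrected by almost the same amount. This replaces the exact foliation by rotations used in \cite{HW2}.

Two things are not claimed. We do not treat singular sets that lie on no orthogonal $C^{1,1}$ curve. Also, our $\Omega$ is a region swept out by leaves, so we do not decide which annuli occur in a prescribed larger domain such as a round ball.

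\section{Notation}
Throughout, $(M,g)$ is a smooth Riemannian three-manifold without boundary. A minimal lamination is a closed set which is locally a product and whose leaves are minimal surfaces of locally bounded curvature. A leaf is a \emph{limit leaf} if other local sheets of the lamination accumulate on it. Convergence to a lamination is meant as in \cite{BT}. By \cite[Part IV, Appendix B]{CM}, a sequence of properly embedded minimal surfaces with locally bounded curvature has a subsequence converging in this sense. Curvature \emph{blows up} at $x$ if $\sup_{\Sigma_n\cap U}|A|\to\infty$ for every neighborhood $U$ of $x$.

For a surface with unit normal $\nu$ we put $H=\dv\nu$. At a minimal surface, the linearization of $-H$ is the Jacobi operator $\Delta+|A|^2+\Ric(\nu,\nu)$. The helicoid $(\sinh s\,e^{i\theta},\theta)\in\mathbb C\times\R$ has metric $\cosh^2s\,(d\theta^2+ds^2)$ and unit normal $(-ie^{i\theta}\sech s,\tanh s)$. Its Jacobi operator is $\sech^2 s\cdot L_0$, where
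\[
L_0=\partial_\theta^2+\partial_s^2+2\sech^2s.
\]
We fix a H\"older exponent $\alpha\in(0,1)$.

\section{Stacks of Minimal Surfaces}
Let $S$ be a compact connected surface with nonempty boundary and interior $S^\circ$, and let $P=\{p_1,\dots,p_m\}\subset S^\circ$, with $m\ge0$. Fix disjoint closed disks $D_i=\{|y|\le1\}\subset S^\circ$, where $y$ is a complex coordinate centered at $p_i$. Let $I$ be a bounded open interval.

\begin{defn}\label{StackDef}
A \emph{stack} is an injective map $\Psi:S\times\bar I\to M$ such that
\begin{enumerate}
\item each $\Psi_t=\Psi(\cdot,t)$ is a smooth minimal embedding, and $t\mapsto\Psi_t$ is Lipschitz in $C^k(S)$ for every $k$;
\item for a continuous choice of unit normal $\nu$, the speed $J=\langle\partial_t\Psi,\nu\rangle$ has a positive lower bound;
\item\label{AxisItem} $\partial_t\Psi(p_i,t)$ is normal to $\Psi_t(S)$ for almost every $t$, and $\Psi_t^*g=|dy|^2$ at $p_i$.
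\end{enumerate}
\end{defn}

The curves $\Psi(p_i,\cdot)$ are the \emph{axes}. Item \eqref{AxisItem} only normalizes the parametrization. Given $m$ disjoint orthogonal trajectories in the interior, it is achieved by composing each $\Psi_t$ with a diffeomorphism of $S$ that has the prescribed $1$-jets at the $p_i$.

An \emph{angle function} is a smooth map $\Theta:S\setminus P\to\R/2\pi\Z$ that equals $\arg y$ in each $D_i$. As $\partial S\ne\emptyset$, one exists for every choice of orientations of the coordinates $y$. These orientations determine the handedness of the axes. The associated \emph{model} is
\[
\HH=\{(y,\theta)\in(S\setminus P)\times\R:\ \Theta(y)\equiv\theta \bmod \pi\}\cup(P\times\R).
\]
Over $D_i$ it is a helicoid, with coordinates $(r,\theta)\in[-1,1]\times\R$ given by $y=re^{i\theta}$. Over $S\setminus P$ it is a covering space, with deck transformation $\sigma(y,\theta)=(y,\theta+\pi)$. Off the axes, let $\varsigma=1$ where $\Theta\equiv\theta\bmod2\pi$ and $\varsigma=-1$ elsewhere. Over $D_i$, $\varsigma$ is the sign of $r$. We set $|r|=1$ outside the $D_i$.

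\begin{thm}\label{StackThm}
Let $\Psi$ be a stack and $\HH$ the model of an angle function. Let $E\subset I$ be relatively closed, and suppose that $\Psi$ is smooth on $S\times(I\setminus E)$. Put $\Omega=\Psi(S^\circ\times I)$. There is a minimal surface sequence $(\Omega,K,\LL,\{\Sigma_n\})$ such that
\begin{enumerate}
\item each $\Sigma_n$ is diffeomorphic to the interior $\HH^\circ$ of $\HH$;
\item $K=\Psi(P\times E)$;
\item the limit leaves of $\LL$ are the surfaces $\Psi_t(S^\circ)\setminus K$ with $t\in E$;
\item for each component $I'$ of $I\setminus E$, the part of $\LL$ in $\Psi(S^\circ\times I')$ is a properly embedded copy of $\HH^\circ$.
\end{enumerate}
If $P=\emptyset$, the same holds with $\HH$ replaced by $\{\varsigma=1\}$.
\end{thm}

The construction takes place in smooth approximations of $\Psi$.

\begin{lem}\label{SmoothLem}
For $\Psi$ and $E$ as above, there are intervals $I_n\Subset I$ increasing to $I$ and smooth stacks $\Psi^n:S\times\bar I_n\to M$ such that
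\begin{enumerate}
\item for each $k$, $\Psi^n_t-\Psi_t\to0$ and $\partial_t\Psi^n_t$ is bounded in $C^k(S)$, uniformly in $t$, and the speeds have a common positive lower bound;
\item $\Psi^n\to\Psi$ smoothly on compact subsets of $S\times(I\setminus E)$;
\item the sets $\Omega_n=\Psi^n(S_n^\circ\times I_n)$ increase to $\Omega$, where $S_n$ is $S$ with a thin collar removed.
\end{enumerate}
\end{lem}

\begin{proof}
Fix exhaustions $I_n$ and $S_n$. Embed $M$ in a Euclidean space and let $\Pi$ be the nearest point projection. Let $\vartheta_n(t)\in[0,1]$ be a cutoff equal to $1$ within distance $1/n$ of $E$ and to $0$ beyond distance $2/n$. Let $\bar\Psi$ be the mollification of $\Psi$ in $t$ at a very small scale $\delta_n$. The map $\Phi=\Pi(\Psi+\vartheta_n(\bar\Psi-\Psi))$ is smooth. Up to an error which tends to zero in each $C^k$ as $\delta_n\to0$, the field $\partial_t\Phi_t$ is an average of the fields $\partial_t\Psi_{t'}$ with $|t'-t|\le\delta_n$. Each of these is annihilated by the linearization of mean curvature at $\Psi_{t'}$. Hence the mean curvature of $\Phi_t$ and its $t$-derivative both tend to zero in each $C^k$. For the same reason, the speed of $\Phi$ is bounded below, and the tangential part of $\partial_t\Phi(p_i,t)$ tends to zero.

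For almost every $t$, $J$ is a Jacobi field on $\Psi_t(S)$ that is bounded above and below. By compactness every leaf carries such a field, so the Dirichlet problems for the Jacobi operators are uniformly solvable. By the implicit function theorem, a normal graph over $\Phi_t$ with zero boundary values is minimal. The graph function is smooth in $t$ and vanishes where $\vartheta_n=0$. It tends to zero in each $C^k$, together with its $t$-derivative.

The orthogonal trajectories of the corrected family are the curves $(y(t),t)$ that solve an equation $y'=X(y,t)$. Here $X$ is uniformly Lipschitz in $y$ and $X(p_i,t)\to0$ uniformly. So the solutions starting at $p_i$ converge to the constant $p_i$ in $C^1$, and smoothly on compact subsets of $I\setminus E$. Composing with diffeomorphisms of $S$ that tend to the identity and have bounded $t$-derivative restores Item \eqref{AxisItem} of Definition \ref{StackDef}. This defines $\Psi^n$.

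The lower bound for the speed makes $\Psi^n$ injective on sets of a fixed size. It is globally injective because it is uniformly close to $\Psi$. The last assertion holds if $\delta_n\to0$ fast enough.
\end{proof}

\section{Spiral Surfaces}\label{SpiralSec}
Fix one of the stacks $\Psi^n$, with $n$ large, and work on $S\times I_n$ with the metric $G=(\Psi^n)^*g$. We write $J$ for its speed and $J_i(t)=J(p_i,t)$. The slices $S\times\{t\}$ are minimal, and
\begin{equation}\label{AxisEq}
G=|dy|^2+J_i(t)^2dt^2\quad\text{along }\{p_i\}\times I_n.
\end{equation}
The metric $G$, its inverse and their derivatives along $S$ are bounded independently of $n$. Its $t$-derivatives need not be, and we compensate for this by making the pitch small.

\begin{defn}
A \emph{scale function} is a smooth $\lambda:I_n\to(0,\eta]$ such that $\lambda(t)\le\dist(t,\partial I_n)$, $|\lambda^{(j)}|\le C_j\lambda^{1-j}$ with universal $C_j$, and the derivatives of $G$ of order at most ten are bounded by $1/\lambda(t)$ on $S\times\{t\}$.
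\end{defn}

Here $\eta$ is a small constant, to be chosen last. All constants, including those implicit in $O(\cdot)$, are independent of $n$ and $\lambda$. We write $O^*(x)$ for a quantity bounded by $C\lambda^{-q}x$, with $q$ an absolute constant. The \emph{pitch} is $\eps=\lambda^N$, where $N$ is an absolute constant so large that every $O^*(x)$ below is $O(\eps^{-1/10}x)$ and $\eps^{1/2}\le\lambda^2$.

Let $T:\R\to I_n$ be a diffeomorphism with $T'=\eps(T)$. We regard $\eps$ and $\eps_i=J_i\eps$ as functions of $\theta$ by means of $T$. Then
\begin{equation}\label{SlowEq}
\partial_\theta^j\log\eps,\ \ \partial_\theta^j\log\eps_i=O^*(\eps^j)\quad(1\le j\le 6),\qquad \eps(\theta')\le C(1+|\theta-\theta'|)^2\eps(\theta).
\end{equation}
The last inequality holds because $\eps^{-1/2}$ has bounded $\theta$-derivative.

Over $D_i$ define $s$ by $r=\eps_i\sinh s$. Let $\zeta(|r|)$ be a cutoff equal to $1$ for $|r|\le\frac12$ and to $0$ for $|r|\ge\frac34$, and put
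\[
R=\zeta\,\eps_i\cosh s+1-\zeta .
\]
Thus $R\ge\eps/C$. Choose an even function $n_1(s)$, vanishing for $|s|\ge1$, and an odd function $n_2(s)$, such that $n_1\sech s+n_2\tanh s=1$. Define a vector field along $(y,\theta)\mapsto(y,T(\theta))$ by
\[
\nn=\Big(-ie^{i\theta}n_1(s),\ \frac{\zeta\,n_2(s)+(1-\zeta)\varsigma}{J(y,T(\theta))}\Big).
\]
It is vertical outside the \emph{cores} $\{|s|<1\}$. For a function $V$ on $\HH$ set
\[
Y[V]=(y,T(\theta))+V\nn,\qquad \NN(V)=-R^2H,
\]
where $H$ is the mean curvature of $Y[V]$ for the normal on the side of $\nn$.

We cover $\HH$ by \emph{boxes}. These are unit squares in the coordinates $(\theta,s)$ near the axes, and lifts of a fixed finite family of charts of $S$ elsewhere. Put
\[
\|f\|_{k,a,b}=\sup_{\text{boxes }B}\ \eps^{-a}R^{-b}\|f\|_{C^{k,\alpha}(B)},
\]
with $\eps$ and $R$ evaluated at a point of $B$.

For $\tau\in[0,\pi]$ we may replace $T(\theta)$ by $T(\theta+\tau)$ in all of these definitions. We indicate this by a subscript $\tau$, and take $\partial_\tau$ at a fixed point of $\HH$. The resulting norms are uniformly equivalent. With $V^\sigma=-V\circ\sigma$, the definitions give
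\begin{equation}\label{SymEq}
Y[V]\circ\sigma=Y_\pi[V^\sigma],\qquad \NN(V)^\sigma=\NN_\pi(V^\sigma).
\end{equation}

Let $L_t$ be the Jacobi operator of the slice at height $t$. Let $\bar R=\zeta|r|+1-\zeta$.

\begin{lem}\label{EstLem}
Suppose $\|V\|_{3,\frac12,1}\le1$. On each box the following hold, where operators are measured from $C^{k+2,\alpha}$ to $C^{k,\alpha}$ for $k=0,1$.
\begin{enumerate}
\item\label{E1} $\NN(0)=O^*(\eps R)$ in $C^{1,\alpha}$.
\item\label{E2} Where $|r|\le\frac12$, $D\NN(V)=L_0+O(R)+O^*(\eps^{1/2})$.
\item\label{E3} Where $|r|\ge r'>0$, $D\NN(V)=\bar R^2L_{T(\theta)}+O^*(\eps^{1/2})$, with a constant depending on $r'$.
\item\label{E4} $\partial_\tau\NN_\tau(V)=O^*(\eps^{3/2}R)$ in $C^{0,\alpha}$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a box. Let $\theta_0$, $t_0=T(\theta_0)$ and $R_0$ be values at one of its points. The image of the box lies in $|t-t_0|\le C\eps^{1/2}$, where $\lambda$ is comparable to $\lambda(t_0)$.

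Suppose first that $|r|\le\frac12$. We use the coordinates and metric
\[
\hat y=y/R_0,\qquad \hat t=J_i(t_0)(t-t_0)/R_0,\qquad \hat G=R_0^{-2}G .
\]
Then $\NN=-(R^2/R_0)\hat H$, where $\hat H$ is the mean curvature for $\hat G$. By \eqref{AxisEq}, $\hat G$ equals the Euclidean metric $G_e$ at the origin. Therefore
\begin{equation}\label{MetricEq}
\hat G-G_e=O^*(R),\qquad (\hat G-G_e)|_{\hat t=0}=O(R),
\end{equation}
together with derivatives. The second bound involves only derivatives of $G$ along $S$.

By \eqref{SlowEq}, $Y[0]$ differs in these coordinates by $O^*(\eps)$ from the helicoid
\[
R_0^{-1}\eps_i(\theta_0)\,(\sinh s\,e^{i\theta},\theta-\theta_0).
\]
The displacement is $V/R_0=O(\eps^{1/2})$ times a vector whose component normal to this helicoid is $1+O(R)+O^*(\eps)$. So Items \eqref{E1} and \eqref{E2} follow from Taylor's theorem if $\hat H$ is replaced by the Euclidean mean curvature $H_e$. It remains to estimate $\hat H-H_e$.

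Where $|s|\le2$ we have $R\le C\eps$. By \eqref{MetricEq}, $\hat H-H_e$ and its derivative in $V/R_0$ are then $O^*(\eps)$, which is enough.

Where $|s|\ge1$ the surface is a graph $\hat t=w(\hat y)$. Here $w=O(\eps/R+\eps^{1/2})$, and $w=O(\eps/R)$ if $V=0$. The horizontal slices are minimal for both metrics. Hence both mean curvatures vanish at $w=0$. Up to sign, their linearizations there have the form $j^{-1}\dv(j^2\nabla\,\cdot\,)$, where $j$ is the speed of the slices. These operators depend only on the values of the metric along $\{\hat t=0\}$. By \eqref{MetricEq},
\begin{equation}\label{SplitEq}
\hat H-H_e=\mathcal Aw+\mathcal E(w),
\end{equation}
where $\mathcal A=O(R)$ is linear, $\mathcal E(w)=O^*(R\|w\|^2)$ and $D\mathcal E(w)=O^*(R\|w\|)$. For $V=0$ the right side of \eqref{SplitEq} is $O^*(\eps)$. In general $D\mathcal E(w)=O^*(\eps^{1/2})$. This proves Items \eqref{E1} and \eqref{E2} near the axes.

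Where $|r|\ge r'$ no rescaling is needed. The surface is the graph over the slice $t_0$ of
\[
w=T(\theta)-t_0+(1+O^*(\eps))\,\varsigma V/J(\cdot,t_0).
\]
Its mean curvature for the upward normal is $-L_{t_0}(Jw)+O^*(\|w\|^2)$. This gives Item \eqref{E3} and the rest of Item \eqref{E1}.

We have now written $\NN(V)$ as a sum of terms, each of which is $O^*(\eps^{1/2}R)$. Differentiating any of their ingredients in $\tau$ multiplies its bound by $O^*(\eps)$. For $R$, $\eps_i$, $J$ and the deviation from the helicoid, this follows from \eqref{SlowEq} and $T'=\eps$. For the metric, we have $\partial_\tau\hat G=O^*(\eps R)$, because $\hat G=G_e$ at the origin for every $\tau$. Finally, $\partial_\tau s=O^*(\eps)$. So, when written in the coordinates $(\theta,s)$, $V$ has a $\tau$-derivative which is $O^*(\eps)$ times a first derivative of $V$. This costs one derivative and proves Item \eqref{E4}.
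\end{proof}

We next find an approximate right inverse.

\begin{lem}\label{InverseLem}
If $n$ is large and $\eta$ is small, there are linear operators $\PP_\tau$ with the following properties, where $\PP=\PP_0$. For $k\in\{0,1\}$, $a\in[\frac12,\frac32]$ and $\|V\|_{3,\frac12,1}\le1$,
\begin{align}
\|\PP_\tau f\|_{k+2,a,1}&\le C\|f\|_{k,a,\frac54},\label{P1}\\
\|D\NN_\tau(V)\PP_\tau f-f\|_{k,a,\frac54}&\le\tfrac12\|f\|_{k,a,\frac54},\label{P2}\\
\|\partial_\tau\PP_\tau f\|_{2,\frac75,1}&\le C\|f\|_{1,\frac12,\frac54}.\label{P3}
\end{align}
Moreover, $(\PP f)^\sigma=\PP_\pi f^\sigma$.
\end{lem}

\begin{proof}
We describe $\PP$. The other $\PP_\tau$ are given by the same formulas. Let $r_0$ be small. Let $\chi(|r|)$ equal $1$ for $|r|\le r_0/2$ and $0$ for $|r|\ge r_0$, and put $\tilde\chi(|r|)=\chi(|r|/2)$. On boxes, these cutoffs are bounded independently of $r_0$. Let $\Gamma$ be the right inverse of $L_0$ given by Lemma \ref{HelicoidLem}, applied at each axis. Suppose $\|f\|_{k,a,5/4}\le1$ and set
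\[
u=\tilde\chi\,\Gamma(\chi f),\qquad h=f-L_0u=(1-\chi)f-[L_0,\tilde\chi]\Gamma(\chi f).
\]
By Lemma \ref{HelicoidLem} and the Schauder estimates, $\|u\|_{k+2,a,1}\le C$, with $C$ independent of $r_0$. We have $R\le Cr_0$ on the support of $u$, and $R\ge\eps/C$. So Item \eqref{E2} of Lemma \ref{EstLem} gives
\[
\|(D\NN(V)-L_0)u\|_{k,a,\frac54}\le Cr_0^{3/4}+C\sup\eps^{3/20}.
\]
Fix $r_0$ so that the first term is at most $\frac18$. The function $h$ vanishes for $|r|\le r_0/2$, and its $C^{k,\alpha}$ norm on each box is at most $C(r_0)\eps^a$.

Let $\delta>0$. For each $t\in\bar I$, apply Lemma \ref{RungeLem} to $\bar R^2$ times the Jacobi operator of $\Psi_t$. The operator so obtained still works, with error $2\delta$, for all nearby elliptic operators. By compactness of $\bar I$ and Lemma \ref{SmoothLem}, there are a finite partition of unity $\{\psi_l\}$ on $\bar I$ and operators $\KK_l$, independent of $n$, such that $\bar R^2L_t\KK_l$ is within $2\delta$ of the identity whenever $t\in\operatorname{spt}\psi_l$ and $n$ is large. Define
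\[
\PP f=u+\sum_l\psi_l(T(\theta))\,\KK_lh .
\]
The $\KK_l$ have finite range, so they respect the weights $\eps^a$, which are almost constant over that range when $\eta$ is small. This gives \eqref{P1}. The derivatives of $\psi_l(T(\theta))$ are $O(\eps)$. So Item \eqref{E3} of Lemma \ref{EstLem} shows that $D\NN(V)$, applied to the sum, differs from $h$ by at most
\[
C(r_0)\delta+C(r_0,\delta)\sup\eps^{2/5}
\]
in the norm $\|\cdot\|_{k,a,5/4}$. Choosing first $\delta$ and then $\eta$ proves \eqref{P2}.

The operator $\PP_\tau$ depends on $\tau$ only through the functions $\psi_l(T(\theta+\tau))$ and the coordinate $s$. The former have $\tau$-derivative $O(\eps)$. The latter replaces $\Gamma$ by its commutator with a vector field of size $O^*(\eps)=O(\eps^{9/10})$, and changes $[L_0,\tilde\chi]$ in the same way. This costs one derivative, and \eqref{P3} follows from Lemma \ref{HelicoidLem} with $a=\frac12$ and $a=\frac75$. The last assertion holds because $\Gamma$ commutes with $(\theta,s)\mapsto(\theta+\pi,-s)$ and the $\KK_l$ commute with $\sigma$.
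\end{proof}

\begin{prop}\label{SpiralProp}
There is an $\eta>0$ such that, for all large $n$ and every scale function $\lambda$, there is a function $V$ on $\HH$ with
\begin{equation}\label{VEq}
\|V\|_{3,\frac12,1}\le1,\qquad |V^\sigma-V|\le C\eps^{11/10}R,
\end{equation}
for which $Y[V]$ is a proper minimal embedding of $\HH$ into $(S\times I_n,G)$.
\end{prop}

\begin{proof}
Put $F_\tau(f)=f-\NN_\tau(\PP_\tau f)$. By \eqref{P1} and \eqref{P2}, $F_\tau$ is a $\frac12$-contraction of a fixed small ball for the norm $\|\cdot\|_{1,1/2,5/4}$ into that normed space. By Lemma \ref{EstLem},
\[
\|F_\tau(0)\|_{1,\frac12,\frac54}\le C\sup\eps^{\frac9{10}-\frac14-\frac12},
\]
which is as small as we like. So the iterates $f_\tau^j=F_\tau^j(0)$ stay close to $0$ and converge to a fixed point $f_\tau$. Then $V=\PP f_0$ satisfies $\NN(V)=0$ and the first bound in \eqref{VEq}.

By \eqref{SymEq} and Lemma \ref{InverseLem}, $f_0^\sigma=f_\pi$, and hence $V^\sigma=\PP_\pi f_\pi$. We compare $f_0$ with $f_\pi$ in a norm with a smaller weight. Item \eqref{E4} of Lemma \ref{EstLem} and \eqref{P3} show that, on each box,
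\[
\|(F_0-F_\pi)(f^j_\pi)\|_{C^{0,\alpha}}\le C\eps^{7/5}R\le C\eps^{11/10}R^{5/4}.
\]
Let $d_j=\|f_0^j-f_\pi^j\|_{0,11/10,5/4}$. Then $d_0=0$, and \eqref{P2} with $k=0$ and $a=\frac{11}{10}$ gives $d_{j+1}\le\frac12d_j+C$. Hence $\|f_0-f_\pi\|_{0,11/10,5/4}\le2C$. The second bound in \eqref{VEq} now follows from \eqref{P1} and \eqref{P3}.

The height $t$ of $Y[V]$ satisfies $t-T(\theta)=O(\eps^{1/2})$, which is much smaller than $\dist(T(\theta),\partial I_n)$. So $Y[V]$ is a proper minimal immersion. Consider a point that lies outside the cores, as does its image under $\sigma$. There the displacement is vertical, and $\nn_\pi-\nn=O^*(\eps)$. By \eqref{SymEq} and \eqref{VEq},
\begin{equation}\label{OrderEq}
t\circ\sigma-t=T(\theta+\pi)-T(\theta)+O(\eps^{11/10})\ge\eps>0 .
\end{equation}

Suppose two points, with angles $\theta_1\le\theta_2$, have the same image. Then $T(\theta_2)-T(\theta_1)=O(\eps^{1/2})$. So $\eps$ and the $\eps_i$ vary on $[\theta_1,\theta_2]$ by a factor as close to $1$ as we like. If both points satisfy $|s|\le2$, their displacements are $O(\eps^{3/2})$, and so $\theta_2-\theta_1=O(\eps^{1/2})$. They then lie in a region which, after rescaling by $1/\eps$, is $C^1$-close to a fixed compact piece of the helicoid. Hence they coincide.

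Otherwise one point lies outside $\{|s|\le2\}$. Then both lie outside the cores and have the same $y$. Thus they differ by a power of $\sigma$, and all the intermediate points also lie outside the cores. By \eqref{OrderEq} they coincide.
\end{proof}

\section{Main Proof}
\begin{proof}[Proof of Theorem \ref{StackThm}]
Take the stacks of Lemma \ref{SmoothLem} and the constant $\eta$ of Proposition \ref{SpiralProp}. Let $\Lambda_n(t)\ge1$ be the maximum of $1$ and the norms on $S\times\{t\}$ of the derivatives of $(\Psi^n)^*g$ of order at most ten. Put
\begin{align*}
m_n(t)&=\min\{\eta,\ 1/\Lambda_n(t),\ \dist(t,E)+1/n\},\\
\mu_n(t)&=\min\Big\{\dist(t,\partial I_n),\ \inf_{t'\in I_n}\big(m_n(t')+|t-t'|\big)\Big\}.
\end{align*}
The function $\mu_n$ is positive and $1$-Lipschitz on $I_n$. A Whitney partition of unity \cite[Chapter VI]{St} gives a scale function $\lambda_n$ with $\mu_n/C\le\lambda_n\le\mu_n$. Thus $\lambda_n\le\dist(\cdot,E)+1/n$. On each compact subset of $I\setminus E$, the $\lambda_n$ have a positive lower bound, because $\Psi^n$ converges smoothly there.

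Let $V_n$ be given by Proposition \ref{SpiralProp}. Let $\Sigma_n$ be the image under $\Psi^n\circ Y[V_n]$ of the part of $\HH$ over $S_n^\circ$. The displacement is vertical near $\partial S$. So $\Sigma_n$ is a minimal surface, properly embedded in $\Omega_n$ and diffeomorphic to $\HH^\circ$. If $P=\emptyset$, we may keep only the part with $\varsigma=1$, and the argument below is unchanged.

First let $I'$ be a component of $I\setminus E$. Translating $\theta$ by a multiple of $2\pi$ and passing to a subsequence, we may assume that $\lambda_n$ converges smoothly on $I'$, and that $T_n$ converges smoothly to a diffeomorphism $T:\R\to I'$. We use here that the limit of the $\lambda_n$ is positive on $I'$ and at most $\dist(\cdot,\partial I')$. Since $|t-T_n|\le C\lambda_n^2$, the points of $\Sigma_n$ over a compact subset of $I'$ have bounded $\theta$. By \eqref{VEq} and elliptic regularity, a subsequence of the $V_n$ converges smoothly on compact subsets of $\HH^\circ$. The limit still satisfies \eqref{VEq}. So, by the last part of the proof of Proposition \ref{SpiralProp}, it defines a proper embedding of $\HH^\circ$ in $\Psi(S^\circ\times I')$. Thus $\Sigma_n$ converges there smoothly and with multiplicity one. A diagonal argument handles all components at once.

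Next let $t\in E$ and $y\in S^\circ\setminus P$. In a small neighborhood of $\Psi(y,t)$, and for large $n$, the pitch is much smaller than the distance to the axes. So $\Sigma_n$ consists there of graphs of small slope over the leaves of $\Psi^n$. Their curvature is bounded, by the interior estimates for minimal graphs. The points of $\Sigma_n$ over $y$ whose value of $T_n$ is closest to $t$ converge to $\Psi(y,t)$.

Finally let $t\in E$ and $y=p_i$. At the point of the $i$-th core where $s=0$ and $T_n=t$, the pitch tends to zero. By \eqref{MetricEq} and \eqref{VEq}, the surfaces rescaled about this point by $1/\eps_i$ converge in $C^2$ to a helicoid. So the curvature blows up at $\Psi(p_i,t)$.

Hence the singular set is $K=\Psi(P\times E)$. A subsequence converges in $\Omega\setminus K$ to a lamination, whose leaves are the surfaces found above. Those over $I\setminus E$ are properly embedded in an open set containing no other leaves, so they are not limit leaves. Now let $t\in E$. Either $t$ is an accumulation point of $E$, or it is an endpoint of a component $I'$ of $I\setminus E$. In the second case the copy of $\HH^\circ$ over $I'$ accumulates on $\Psi_t(S^\circ)$. In both cases $\Psi_t(S^\circ)\setminus K$ is a limit leaf.
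\end{proof}

\begin{rem}
Over each $D_i$ the surface $\Sigma_n$ is a disk, and elsewhere it is locally a union of graphs. By the convex hull property, small balls of a fixed size therefore meet $\Sigma_n$ in disks. Taking $E=I$, we see that every stack is the limit of a locally simply connected sequence whose singular set is the union of the axes.
\end{rem}

\section{Minimal Disk Sequences}
There are two cases in which the surfaces of Theorem \ref{StackThm} are disks. If $S$ is a disk and $m=1$, then $\HH$ consists of two copies of the universal cover of $S\setminus P$, joined along the axis. If $S$ is an annulus, $m=0$ and $\Theta$ has degree one, then $\{\varsigma=1\}$ is the universal cover of $S$.

\begin{proof}[Proof of Theorem \ref{LeafThm}]
By strict stability, the Jacobi field on $L$ with boundary values $1$ is positive. By the implicit function theorem, the minimal normal graphs over $L$ with constant boundary values $t$ form a smooth family of positive speed for $|t|$ small. If $L$ is a disk, we take as axis the orthogonal trajectory through the given point. This gives a smooth stack. Apply Theorem \ref{StackThm} with $E=\{0\}$.
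\end{proof}

For Theorem \ref{LocalThm}, it remains to fill in the gaps of a lamination.

\begin{lem}\label{FillLem}
Let $\MM$, $p$ and $c$ be as in Theorem \ref{LocalThm}. There is a stack $\Psi$ of disks with one axis, whose image is an arbitrarily small neighborhood of $p$, and a relatively closed set $E\subset I$, such that $\Psi$ is smooth on $S\times(I\setminus E)$ and
\[
\MM\cap\Omega=\Psi(S^\circ\times E),\qquad c\cap\MM\cap\Omega=\Psi(P\times E).
\]
\end{lem}

\begin{proof}
After rescaling, choose coordinates $(x,x_3)\in\R^2\times\R$ centered at $p$ with the following properties on a large cylinder. The metric is smoothly close to the Euclidean metric. The leaves near $p$ are almost horizontal graphs over $\{|x|\le5\}$. The curve is $c(t)=(\gamma(t),t)$, with $\gamma$ small in $C^{1,1}$.

Each such leaf meets $c$ exactly once. Let $E_0=\{t\in[-1,1]:c(t)\in\MM\}$, and for $t\in E_0$ let the graph of $u_t$ be the leaf through $c(t)$. If $t>t'$, then $u_t-u_{t'}$ is a positive solution of a linear elliptic equation, and it is at most $2(t-t')$ at $\gamma(t)$. By the Harnack inequality and the Schauder estimates, $t\mapsto u_t$ is Lipschitz on $E_0$ in each $C^k(\{|x|\le4\})$. Let $h_t$ be the restriction of $u_t-t$ to $\{|x|=3\}$.

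Let $\xi,\beta\in\R^2$ and $h\in C^{2,\alpha}(\{|x|=3\})$ be small, and let $|t|\le1$. There is a unique small affine function $\ell$ such that the minimal graph with boundary values $t+h+\ell$ passes through $(\xi,t)$ with gradient $\beta$. The graph function $U(t,\xi,\beta,h)$ depends smoothly on the data. This follows from the implicit function theorem, because an affine function is harmonic and is determined by its $1$-jet at $\xi$. For $t\in E_0$, uniqueness gives $u_t=U(t,\gamma(t),\nabla u_t(\gamma(t)),h_t)$.

Extend $h_t$ from $E_0$ to $[-1,1]$, linearly across each gap and constantly beyond the extreme points of $E_0$. Similarly, replace $\gamma$ in each gap by the cubic with the same $1$-jets at the endpoints, and by an affine function beyond the extreme points. The new function $\tilde\gamma$ is small in $C^{1,1}$. Let $\beta(t)$ be the gradient of the plane that is orthogonal to $\tilde c(t)=(\tilde\gamma(t),t)$. Define
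\[
u_t=U(t,\tilde\gamma(t),\beta(t),h_t),\qquad |t|\le1.
\]
This agrees with the earlier $u_t$ on $E_0$. It is smooth in $t$ off $E_0$. By interior estimates, it is Lipschitz in $t$ in each $C^k(\{|x|\le2\})$.

The normal speed of these graphs is close to $1$ along $\tilde c$, and it has bounded gradient along each graph. Hence they foliate a neighborhood of $p$, with $\tilde c$ as an orthogonal trajectory. Restricting to small disks centered on $\tilde c$ and to a short interval $I\ni0$, and normalizing, gives the stack. Take $E=E_0\cap I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LocalThm} and Corollary \ref{IffCor}]
Apply Theorem \ref{StackThm} to the stack of Lemma \ref{FillLem}. Since $\HH^\circ$ is a disk, this proves Theorem \ref{LocalThm}. An orthogonal trajectory of a minimal foliation is $C^{1,1}$, so the theorem gives the sufficiency in Corollary \ref{IffCor}. The necessity is the theorem of Meeks \cite{M1,M2} recalled in the introduction.
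\end{proof}

\appendix
\section{The Jacobi Operator of the Helicoid}
In this appendix $R=\eps_i(\theta)\cosh s$ on the whole $(\theta,s)$-plane. We use only the last inequality of \eqref{SlowEq} and the fact that $\eps_i$ is comparable to $\eps$.

\begin{lem}\label{HelicoidLem}
There is an integral operator $\Gamma$, independent of $\eps$ and commuting with translations in $\theta$ and with $s\mapsto-s$, that has the following property. If $0\le a\le\frac32$, $f$ is supported in $\{R\le1\}$, and $|f|\le\eps^aR^{5/4}$, then
\[
L_0\Gamma f=f,\qquad |\Gamma f|\le C\eps^a(R+R^{5/4}).
\]
\end{lem}

\begin{proof}
The Fourier transform in $\theta$ turns $L_0$ into $\partial_s^2+2\sech^2s-k^2$. The homogeneous equation has the solutions $v_\pm=e^{\pm ks}(k\mp\tanh s)$, with Wronskian $2k(k^2-1)$. For $\operatorname{Re}k>1$ there is therefore a Green function
\[
g_k(s,s')=-\frac{v_+(\min\{s,s'\})\,v_-(\max\{s,s'\})}{2k(k^2-1)} .
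\]
It satisfies $|g_k|\le C|k|^{-1}e^{-1.05|s-s'|}$ for $\operatorname{Re}k\ge1.05$.

Let $b_k(s,s')$ be the kernel that solves the inhomogeneous equation with zero Cauchy data at $s=0$. It vanishes unless $s'$ lies between $0$ and $s$, and it is an even entire function of $k$. Since $\sech^2$ is integrable, Gronwall's inequality gives $|b_k|\le Ce^{1.2|s-s'|}$ for complex $|k|\le1.2$.

Let $\psi(k)$ be an even cutoff equal to $1$ for $|k|\le1.1$ and to $0$ for $|k|\ge1.15$. Put $m=\psi b_k+(1-\psi)g_{|k|}$. The Cauchy estimates give $|\partial_k^jm|\le C_j(1+|k|)^{-1}\omega$, where
\[
\omega(s,s')=\begin{cases}e^{1.2(|s|-|s'|)},&|s'|\le|s|,\\ e^{-1.05(|s'|-|s|)},&|s'|>|s|.\end{cases}
\]
Let $\Gamma(\theta;s,s')$ be the inverse Fourier transform of $m$. By Plancherel's theorem and the Cauchy--Schwarz inequality,
\[
\int(1+|\theta|)^j|\Gamma(\theta;s,s')|\,d\theta\le C_j\,\omega(s,s')\quad\text{for every }j.
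\]
Define $\Gamma f(\theta,s)=\iint\Gamma(\theta-\theta';s,s')f(\theta',s')\,d\theta'ds'$.

As $R\le1$ on its support, $f$ satisfies $|f|\le\eps^aR^b$ both for $b=\frac54$ and for $b=1$. For either value, \eqref{SlowEq} gives
\[
|f(\theta',s')|\le C(1+|\theta-\theta'|)^6e^{b(|s'|-|s|)}\,\eps(\theta)^aR(\theta,s)^b .
\]
Use $b=\frac54$ where $|s'|\le|s|$, and $b=1$ where $|s'|>|s|$. Both integrals converge, and they give the stated bound. The identity $L_0\Gamma f=f$ holds for smooth compactly supported $f$ by construction, and in general, in the sense of distributions, by dominated convergence.
\end{proof}

\section{A Runge-Type Lemma}
Let $Z=S\setminus\bigcup_i\{|y|\le r_0/4\}$ and let $\tilde Z$ be the part of $\HH$ over $Z$. It is a covering space of $Z$. We use uniform H\"older norms on $\tilde Z$.

\begin{lem}\label{RungeLem}
Let $L$ be a second order elliptic operator on $\bar Z$ with smooth real coefficients, and let $\delta>0$. There is a linear operator $\KK$, defined on functions on $\tilde Z$ that vanish for $|r|\le r_0/2$, such that
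\begin{enumerate}
\item $\KK f$ vanishes near $|r|=r_0/4$, and $\KK$ commutes with $\sigma$;
\item $\KK$ has finite range, that is, the value of $\KK f$ at $(y,\theta)$ depends only on the values of $f$ where $|\theta'-\theta|\le C$;
\item for $k=0,1$, $\KK$ is bounded from $C^{k,\alpha}$ to $C^{k+2,\alpha}$, and
\[
\|L\KK f-f\|_{C^{k,\alpha}}\le\delta\|f\|_{C^{k,\alpha}}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Attach an open collar to $Z$ along $\partial S$. Extend $L$ and the covering to obtain $\tilde Z^+\to Z^+$. We extend each $f$ a short way into the collar by a fixed local extension operator, bounded in $C^0$, $C^{0,\alpha}$ and $C^{1,\alpha}$. The supports of the extended functions then lie over a fixed compact subset of $Z^+$.

Take a parametrix $\KK_0$ for $L$ on $Z^+$, supported very near the diagonal, and lift it to $\tilde Z^+$. Then $L\KK_0f=f-Qf$, where $Q$ has a smooth kernel supported near the diagonal. Choose $\varphi\in C_c^\infty(\tilde Z^+)$ whose translates under the powers of $\sigma$ sum to $1$ on the supports of all the $f$. The operator $Q\varphi$ has a smooth compactly supported kernel. This kernel can be approximated in $C^2$, with supports in a fixed compact set, by finite sums $\sum_lg_l(x)h_l(x')$ with $g_l,h_l\in C_c^\infty(\tilde Z^+)$.

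Let $X$ be the space of restrictions to $\tilde Z$ of functions in $C_c^\infty(\tilde Z^+)$, with the norm
\[
\|g\|_X=\sum_{j\in\Z}\ \sup_{\tilde Z\cap\{j\pi\le\theta\le(j+1)\pi\}}\big(|g|+|\nabla g|+|\nabla^2g|\big).
\]
We claim that the restrictions of the functions $Lu$, with $u\in C_c^\infty(\tilde Z^+)$, are dense in $X$. A continuous functional on $X$ that annihilates them defines a distribution $\mu$ on $\tilde Z^+$. It satisfies $L^*\mu=0$ and vanishes over the collar. So $\mu$ is smooth. Every component of $\tilde Z^+$ covers the connected surface $Z^+$, and hence meets the part over the collar. By unique continuation \cite{Ar}, $\mu=0$. The claim follows from the Hahn--Banach theorem.

Choose $u_l\in C_c^\infty(\tilde Z^+)$ with $\|Lu_l-g_l\|_X$ very small, and put
\[
\KK f=\KK_0f+\sum_{j\in\Z}\sum_l(u_l\circ\sigma^j)\int(h_l\circ\sigma^j)f .
\]
The sum is locally finite, and the first two assertions and the boundedness of $\KK$ are clear. On $\tilde Z$, the error $L\KK f-f$ is the sum of the translates of the two approximation errors. As $\|\cdot\|_X$ sums over all periods, this error is bounded in $C^2$ by an arbitrarily small multiple of $\sup|f|$.
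\end{proof}

\end{document}
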